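\documentclass{article}
\usepackage[title]{appendix}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Ent}{\mathrm{Ent}}

\title{Random walks in arbitrary i.i.d.\ environment with rare long jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random walks on $\Z^d$ in i.i.d.\ environments whose jump probabilities are comparable to a fixed kernel $p$ with $p(z)\ge c|z|^{-d-s}$. We assume no reversibility, symmetry or drift, and the disorder need not be small. If $p$ has finite variance and $s<2d/3$, which is possible in every dimension $d\ge4$, we prove a quenched invariance principle with a deterministic velocity and a non-degenerate covariance. Thus every i.i.d.\ environment with bounded jumps becomes diffusive when an arbitrarily small proportion of its steps is drawn from such a kernel. For $s<2d/3$ we also construct an absolutely continuous invariant measure for the environment seen from the walker, and for $s<d$ we prove transience. The time reversal identity available in Dirichlet and hypergeometric environments is replaced by a decision tree inequality. Without any long jumps, this inequality shows that in $d\ge4$ the quenched law, averaged over the starting point, is asymptotically deterministic on the diffusive scale.
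\end{abstract}

\section{Introduction}

A random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge3$, is expected to be transient and diffusive, whatever the law of the environment. The known invariance principles each rely on an additional feature. The walk may be ballistic \cite{BZ08,RAS09}, balanced \cite{Law82,BD14}, or a small isotropic perturbation of the simple random walk \cite{BK91,SZ06}, or the environment may be doubly stochastic \cite{KT17,Tot18}. Recent preprints settle the directional zero--one law and the ballisticity conjecture \cite{Ope26a,Ope26b}, but they do not describe walks of zero speed. For such walks at strong disorder there is no general way even to construct an invariant measure for the environment seen from the walker.

Dirichlet environments are an exception. Their law is stable under time reversal, and Sabot used this to prove transience in $d\ge3$ \cite{Sab11} and to decide when an absolutely continuous invariant measure exists \cite{Sab13}; see \cite{ST17} for a survey. Orenshtein and Sabot \cite{OS18} asked how far this strategy reaches, and extended it to one-dependent walks in hypergeometric environments. They also expressed the belief that no other i.i.d.\ environment has the time reversal property. General laws therefore call for a different mechanism.

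This paper gives such a mechanism for walks that occasionally make a long jump. Take any i.i.d.\ environment with bounded jumps on $\Z^d$, $d\ge4$. At each step, with a probability $\eps>0$ as small as one likes, use instead a fixed kernel of order $|z|^{-d-s}$, where $2<s<2d/3$. We prove that the resulting walk is transient, has an absolutely continuous invariant measure, and satisfies a non-degenerate quenched invariance principle. The added jumps have finite variance, so they do not change the diffusive scale, and in high dimension they may have many finite moments. The long jumps may also be random.

To our knowledge, this is the first invariance principle for non-reversible i.i.d.\ environments that imposes no condition on the drift, the symmetries or the strength of the disorder. For walks with unbounded jumps, invariance principles were known in the reversible and balanced cases \cite{BCKW21,CCKW21}. The closest result in spirit is that of Bolthausen, Sznitman and Zeitouni \cite{BSZ03}. There the disorder may also be strong, but the projection of the walk on sufficiently many coordinates has to be a random walk that does not feel the environment. We do not settle the nearest neighbour conjecture, and our invariance principle does not reach $d=3$; see Remark \ref{rem:limits}.

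The main idea is to regard the walk as an algorithm that reads the environment one site at a time. The argument of O'Donnell, Saks, Schramm and Servedio \cite{OSSS05} bounds the fluctuations of its output by the probability of reading a given site, multiplied by the total influence of the sites. Ellipticity makes the total influence on a walk of $n$ steps at most of order $\sqrt n$, in analogy with the bound of O'Donnell and Servedio for monotone decision trees \cite{OSe07}. We estimate single-site influences through the Green function, as Gloria and Otto do in stochastic homogenization \cite{GO11}. We also use an entropy estimate in the spirit of \cite{BDKY15}, and we pass from covariances to moments as in \cite{Cha07}. The last step is the martingale approximation of Maxwell and Woodroofe \cite{MW00}, applied to random environments as in \cite{RAS05}.

\section{Statement of the results}

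\subsection{The model on $\Z^d$}

An environment is a family $\om=(\om_x)_{x\in\Z^d}$ of probability measures on $\Z^d$. Under $\PP$, with expectation $\E$, the $\om_x$ are i.i.d. Given $\om$, the walk $(X_k)$ is the Markov chain with kernel
\[
\Pi(x,y):=\om_x(y-x).
\]
Its quenched law from $x$ is $P_{x,\om}$, with expectation $E_{x,\om}$. Its annealed law is $\PP_x=\int P_{x,\om}\,d\PP$, with expectation $\E_x$. We write $|\cdot|$ for the supremum norm on $\R^d$ and $\|\cdot\|_m$ for the norm of $L^m(\PP)$. The shifts are $(\tau_x\om)_y=\om_{x+y}$.

We always assume the following form of uniform ellipticity.
\begin{itemize}
\item[(E)] There are $\Lambda\ge1$ and a deterministic probability $p$ on $\Z^d$, with $\sum_z|z|p(z)<\infty$, such that almost surely
\[
\Lambda^{-1}p(z)\le\om_0(z)\le\Lambda p(z)\qquad\text{for all }z\in\Z^d.
\]
\end{itemize}
Uniformly elliptic nearest neighbour environments satisfy (E). The presence of long jumps is expressed by
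\begin{itemize}
\item[(J$_s$)] There is $c_0>0$ such that $p(z)\ge c_0|z|^{-d-s}$ for all $z\ne0$.
\end{itemize}
Together, (E) and (J$_s$) force $s>1$.

\begin{exam}\label{ex:main}
Let $\om'$ be any i.i.d.\ environment with bounded jumps, not necessarily elliptic. Let $p(z)$ be proportional to $(1+|z|)^{-d-s}$, with $s>1$. For every $\eps\in(0,1)$, the environment $\om_x=(1-\eps)\om'_x+\eps p$ satisfies (E) and (J$_s$).
\end{exam}

\subsection{Transience and the invariant measure}

The first statement is elementary.

\begin{prop}\label{prop:transience}
Assume {\rm(E)} and {\rm(J$_s$)} with $s<d$. Then the walk is transient in $\PP$-almost every environment.
\end{prop}

The environment seen from the walker, $\overline\om_k:=\tau_{X_k}\om$, is a Markov chain on the space of environments.

\begin{thm}\label{thm:invariant}
Assume {\rm(E)} and {\rm(J$_s$)} with $s<2d/3$. Then $(\overline\om_k)$ has a unique invariant probability $\QQ$ that is absolutely continuous with respect to $\PP$, and $\QQ$ is ergodic. Its density $\pi$ satisfies $\E[\pi^{1+\delta}]<\infty$ for some $\delta>0$, and $\E[\pi^{-m}]<\infty$ for every $m>0$.
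\end{thm}

\subsection{The quenched invariance principle}

Let $\mathsf d(\om):=\sum_z z\,\om_0(z)$ be the local drift, which is bounded by (E). Our main result is the following.

\begin{thm}\label{thm:clt}
Assume {\rm(E)}, {\rm(J$_s$)} with $s<2d/3$, and $\sum_z|z|^2p(z)<\infty$. Let $v:=\E_\QQ[\mathsf d]$. There is a deterministic positive definite matrix $\Sigma$ such that, for $\PP$-almost every $\om$, the law under $P_{0,\om}$ of
\[
\left(\frac{X_{\lfloor nt\rfloor}-ntv}{\sqrt n}\right)_{t\ge0}
\]
converges in the Skorokhod space to that of a Brownian motion with covariance $\Sigma$.
\end{thm}

The theorem applies to Example \ref{ex:main} whenever $d\ge4$ and $2<s<2d/3$, for all $\om'$ and all $\eps>0$. It includes walks of zero speed, since $v=0$ when $\PP$ is invariant under the reflection $x\mapsto-x$.

\begin{rem}\label{rem:limits}
Finite variance forces $s>2$, so Theorem \ref{thm:clt} requires $d\ge4$. Dimension three is exactly borderline for the method. In that dimension, Proposition \ref{prop:transience} covers kernels of finite variance with $2<s<3$, whereas Theorem \ref{thm:invariant} needs $s<2$. Our constants are not uniform as $\eps\to0$ in Example \ref{ex:main}, so the results above say nothing about $\om'$ itself.
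\end{rem}

\subsection{Self-averaging without long jumps}

For a real number $n\ge2$, let $T=T_n$ be independent of the walk and of the environment, with
\[
P(T=k)=\tfrac1n\left(1-\tfrac1n\right)^k,\qquad k\ge0.
\]
Thus $T+1$ has mean $n$. Put
\[
R_n(x,y):=P_{x,\om}[X_T=y],\qquad \rho_n(y):=\sum_{x\in\Z^d}R_n(x,y).
\]
The function $\rho_n$ is the density obtained at time $T$ from one walker at each site, and it has mean one. For an integer $r\ge1$, let $B_r:=\{z\in\Z^d:0<|z|\le r\}$ and $\Theta_r(x,y):=|B_r|^{-1}\one_{\{y-x\in B_r\}}$.

\begin{thm}\label{thm:self}
Assume only {\rm(E)}. For every $m\ge2$ there is $C=C(d,m,\Lambda,p)$ such that the following hold for $n\ge2$ and $1\le r\le n$.
\begin{enumerate}
\item For every $\varphi:\Z^d\to[-1,1]$, the average $f:=|B_r|^{-1}\sum_{x\in B_r}E_{x,\om}[\varphi(X_T)]$ satisfies
\[
\|f-\E f\|_m\le C\left(n^{3/2}r^{-d}\right)^{1/2}.
\]
\item The average $\overline\rho:=|B_r|^{-1}\sum_{y\in B_r}\rho_n(y)$ satisfies
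\[
\|(1-\overline\rho)_+\|_m\le C\left(n^{3/2}r^{-d}\log n\right)^{1/2}.
\]
\end{enumerate}
\end{thm}

For $d\ge4$ both bounds are polynomially small at the diffusive scale $r\approx\sqrt n$. This holds in every uniformly elliptic nearest neighbour i.i.d.\ environment.

\section{Killed walks and uniform jumps}

\subsection{Fields and kernels}

We identify a function $\mu$ of the environment with the stationary field $\mu(x):=\mu(\tau_x\om)$. Kernels act on the two sides by
\[
Ku(x)=\sum_yK(x,y)u(y),\qquad \mu K(y)=\sum_x\mu(x)K(x,y).
\]
All our kernels are covariant, meaning that $K(\om;x,y)=K(\tau_x\om;0,y-x)$. For $K\ge0$, stationarity gives the mass transport identity
\begin{equation}\label{eq:mt}
\E\sum_xK(x,0)=\E\sum_yK(0,y).
\end{equation}
In particular, if $K$ is stochastic, then $\|\mu K\|_1\le\|\mu\|_1$, with equality when $\mu\ge0$.

We write $\lambda=1/n$ and $G_n:=\sum_{k\ge0}(1-\lambda)^k\Pi^k$, so that $R_n=\lambda G_n$. The row sums of $G_n$ equal $n$, and
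\[
G_ng(x)=E_{x,\om}\Big[\sum_{k=0}^Tg(X_k)\Big].
\]
By (E), $E_{x,\om}|X_T-x|\le Cn$. For a bounded function $u$ on $\Z^d$, set
\[
|\nabla u|(y):=\sum_z\Pi(y,z)\,|u(z)-\Pi u(y)|.
\]

\subsection{Splitting off a uniform jump}\label{sec:split}

Assume (J$_s$) and let $q_r:=c_0r^{-s}/(2\Lambda)$. Since $|B_r|\ge r^d$, we have $q_r\Theta_r(0,z)\le p(z)/(2\Lambda)$ for all $z$. In particular $q_r\le1/2$, and we may write
\begin{equation}\label{eq:split}
\Pi=q_r\Theta_r+(1-q_r)\Pi^{(r)}.
\end{equation}
Here $\Pi^{(r)}$ is the kernel of an i.i.d.\ environment that satisfies (E) with the same $p$ and with $2\Lambda$ in place of $\Lambda$. Its kernel $R_n$ at $n=1/q_r$ is the stochastic kernel
\[
K_r:=q_r\sum_{k\ge0}(1-q_r)^k(\Pi^{(r)})^k.
\]

By \eqref{eq:split}, we can realize the walk by marking each step independently with probability $q_r$. Marked steps follow $\Theta_r$ and the others follow $\Pi^{(r)}$. Let $\sigma_r$ be the first $k$ such that the step from $X_k$ to $X_{k+1}$ is marked. It is geometric with parameter $q_r$, and independent of $\om$ and $T$.

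\subsection{A remark on the exponent}

A walk of $n$ steps, started uniformly in a set of $r^d$ points, reads a given site with probability at most $n/r^d$. Multiplying by the total influence $\sqrt n$ gives the quantity $n^{3/2}r^{-d}$ of Theorem \ref{thm:self}. The long jumps supply a uniform starting point at scale $r$ about every $r^s$ steps. So we need $r^s\ll n\ll r^{2d/3}$, which is possible exactly when $s<2d/3$. Asking instead that the paths before and after the jump be disjoint would lead to $s<d/2$, and would leave out $d=4$.

Whenever $s<2d/3$ is assumed, we fix $\theta$ and $\gamma$ with
\begin{equation}\label{eq:theta}
\frac3{2d}<\theta<\frac1s,\qquad 0<\gamma<\gamma_0:=\frac12\min\Big\{1-s\theta,\ d\theta-\frac32\Big\}.
\end{equation}

\section{Main tools}

For $y\in\Z^d$, let $\om^y$ be $\om$ with $\om_y$ replaced by an independent copy. For a function $\Phi$ of the environment, write $\Phi^y:=\Phi(\om^y)$. The pair $(\om,\om^y)$ is exchangeable.

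\subsection{The walk as a decision tree}

The next lemma is the argument of \cite{OSSS05}, applied to the walk.

\begin{lem}\label{lem:osss}
Start the walk uniformly in a finite set $A$. Let $F$ be a function of $T$, of $X_0,\dots,X_T$ and of $\om_{X_0},\dots,\om_{X_T}$, with $|F|\le M$. Let $f(\om)$ be the quenched expectation of $F$. Then, for every bounded measurable $\Phi$,
\[
|\Cov(f,\Phi)|\le\frac{Mn}{|A|}\sum_y\E|\Phi-\Phi^y|.
\]
\end{lem}

\begin{proof}
Let $y_1,\dots,y_N$ be the distinct sites among $X_0,\dots,X_T$, in the order of their first visits, and let $J$ be the set of these sites. Let $\om'$ be a copy of $\om$, independent of everything else. For $0\le j\le N$, obtain $\om^{[j]}$ from $\om$ by replacing the coordinates at $y_1,\dots,y_j$ by those of $\om'$.

On $\{N>j\}$, condition on $T$, on the path up to the first visit to $y_{j+1}$, and on $\om_{y_1},\dots,\om_{y_j}$. The quenched probability of this piece of path involves only those $j$ coordinates, so the other coordinates of $\om$ are still i.i.d.\ with their original law. Hence, conditionally, $(\om^{[j]},\om^{[j+1]})$ has the law of $(\om,\om^y)$ with $y=y_{j+1}$. For the same reason, $\om^{[N]}$ has law $\PP$ and is independent of $F$. Therefore
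\[
\Cov(f,\Phi)=\E\big[F\,\big(\Phi(\om^{[0]})-\Phi(\om^{[N]})\big)\big],
\]
and telescoping gives
\[
|\Cov(f,\Phi)|\le M\sum_{j\ge0}\sum_y\PP[N>j,\ y_{j+1}=y]\ \E|\Phi-\Phi^y|
=M\sum_y\PP[y\in J]\ \E|\Phi-\Phi^y|.
\]
By translation invariance,
\[
\PP[y\in J]=\frac1{|A|}\sum_{x\in A}\PP_0[y-x\in J]\le\frac{\E_0|J|}{|A|}\le\frac n{|A|}.\qedhere
\]
\end{proof}

We will take $\Phi=\tilde f^{\,m-1}$, where $f$ is bounded, $\tilde f=f-\E f$ and $m\ge2$ is even. Then $\Cov(f,\Phi)=\E\tilde f^{\,m}$, and
\[
|\Phi-\Phi^y|\le(m-1)\big(\tilde f^{\,m-2}+(\tilde f^y)^{m-2}\big)|f-f^y|.
\]
Suppose that $\sum_y|f-f^y|\le W(\om)$, whatever the resampled values. Exchangeability and H\"older's inequality then give
\begin{equation}\label{eq:moment}
\sum_y\E|\Phi-\Phi^y|\le2(m-1)\,\|\tilde f\|_m^{m-2}\,\|W\|_{m/2}.
\end{equation}

\subsection{The influence of one site}

\begin{lem}\label{lem:site}
Let $g(x)$ be a bounded function of $x$ and $\om_x$, and let $u=G_ng$. Then
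\[
|u^y(x)-u(x)|\le\Lambda^4\,G_n(x,y)\,\big(|\nabla u|(y)+|g^y(y)-g(y)|\big).
\]
\end{lem}

\begin{proof}
We have $(I-(1-\lambda)\P^{\vphantom{y}}{}\hspace{-0.62em}\phantom{\Pi}\hspace{-0.1em}\llap{$\Pi$}^y)(u^y-u)=g^y-g+(1-\lambda)(\Pi^y-\Pi)u$, and the right side is supported at $y$. Hence
\[
u^y(x)-u(x)=G_n^y(x,y)\big[g^y(y)-g(y)+(1-\lambda)(\Pi^y-\Pi)u(y)\big].
\]
By (E), $|\Pi^y(y,z)-\Pi(y,z)|\le\Lambda^2\Pi(y,z)$. These differences sum to zero over $z$, so $|(\Pi^y-\Pi)u(y)|\le\Lambda^2|\nabla u|(y)$.

It remains to show that $G_n^y(x,y)\le\Lambda^2G_n(x,y)$. With $H_y:=\inf\{k\ge0:X_k=y\}$,
\[
G_n(x,y)=\frac{P_{x,\om}[H_y\le T]}{\lambda+(1-\lambda)\sum_z\Pi(y,z)P_{z,\om}[H_y>T]}.
\]
The hitting probabilities do not depend on $\om_y$, and $\Pi^y(y,z)\ge\Lambda^{-2}\Pi(y,z)$. The claim follows.
\end{proof}

\subsection{Energy and entropy}

\begin{lem}\label{lem:energy}
Let $g$ be bounded, $u=G_ng$ and $F=\sum_{k=0}^Tg(X_k)$. Then
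\[
G_n|\nabla u|(x)\le\big(2n\,E_{x,\om}[F^2]\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $w(x)=E_{x,\om}[F^2]$. The Markov property gives
\[
u=g+(1-\lambda)\Pi u,\qquad w=g^2+2(1-\lambda)g\,\Pi u+(1-\lambda)\Pi w.
\]
Consequently
\[
(I-(1-\lambda)\Pi)(w-u^2)=(1-\lambda)\big(\Pi(u^2)-(1-\lambda)(\Pi u)^2\big)\ge\tfrac12|\nabla u|^2.
\]
Applying $G_n$ yields $G_n(|\nabla u|^2)\le2w$. We conclude by Cauchy--Schwarz, since $G_n$ has row sums $n$.
\end{proof}

\begin{lem}\label{lem:entropy}
Let $B\subset\Z^d$ and $h=R_n\one_B$. Then
\[
\Big(\sum_xG_n|\nabla h|(x)\Big)^2\le8\,\sum_xE_{x,\om}[T+1;X_T\in B]\ \sum_xh(x)\log\frac1{h(x)}.
\]
\end{lem}

\begin{proof}
Let $\psi(t)=t\log t$ and $\Ent:=\Pi\psi(h)-\psi(\Pi h)$. We have $h=\lambda\one_B+(1-\lambda)\Pi h$, so $\Pi h\le2h$. Pinsker's inequality, for the probabilities $\Pi(y,\cdot)h(\cdot)/\Pi h(y)$ and $\Pi(y,\cdot)$, gives
\[
|\nabla h|^2\le2\,\Pi h\cdot\Ent\le4h\cdot\Ent.
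\]
Since $\psi$ is convex and $\psi(0)=\psi(1)=0$,
\[
\psi(h)\le(1-\lambda)\psi(\Pi h)=(1-\lambda)\big(\Pi\psi(h)-\Ent\big).
\]
Applying $G_n$ gives $G_n\Ent\le2h\log(1/h)$. Finally, $G_nh(x)=E_{x,\om}[T+1;X_T\in B]$. The lemma follows from Cauchy--Schwarz for the weights $\sum_xG_n(x,y)$, $y\in\Z^d$.
\end{proof}

\section{Spatial averages are almost deterministic}

In this section we prove Theorem \ref{thm:self}. Constants depend only on $d,m,\Lambda,p$. We may assume that $m$ is even.

\subsection*{Averaging the starting point}

We have $E_{x,\om}[\varphi(X_T)]=G_ng(x)$ with $g=\varphi/n$. This $g$ does not depend on $\om$, and $|\sum_{k\le T}g(X_k)|\le(T+1)/n$, which has second moment at most $2$. Lemmas \ref{lem:site} and \ref{lem:energy} therefore give $\sum_y|f-f^y|\le2\Lambda^4\sqrt n$. Apply Lemma \ref{lem:osss} with $A=B_r$ and $F=\varphi(X_T)$, and then \eqref{eq:moment}. We obtain
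\[
\|\tilde f\|_m^m\le Cn^{3/2}r^{-d}\,\|\tilde f\|_m^{m-2},
\]
which is part 1.

\subsection*{Averaging the end point}

Write $B=B_r$ and $h=R_n\one_B$, so that $\overline\rho=|B|^{-1}\sum_xh(x)$ and $\E\overline\rho=1$. Apply Lemma \ref{lem:osss} with $F=|A|\,|B|^{-1}\one_{\{X_T\in B\}}$ and let $A$ increase to $\Z^d$. The quenched expectation of $F$ converges to $\overline\rho$ in $L^1$. Hence, for bounded $\Phi$,
\begin{equation}\label{eq:covdensity}
|\Cov(\overline\rho,\Phi)|\le\frac n{|B|}\sum_y\E|\Phi-\Phi^y|.
\end{equation}

We next bound the total influence. By Lemma \ref{lem:site},
\[
\sum_y|\overline\rho-\overline\rho^{\,y}|\le W:=\frac{\Lambda^4}{|B|}\sum_xG_n|\nabla h|(x).
\]
Introduce
\[
Y:=\frac{T+1}n+\log\big(1+n+|X_T-X_0|\big),\qquad S:=\frac1{|B|}\sum_xE_{x,\om}[Y;X_T\in B].
\]
The inequality $t\log(a/t)\le a$, used with $a=(1+|x|)^{-d-1}$, gives
\[
h(x)\log\frac1{h(x)}\le(d+1)\,h(x)\log(1+|x|)+(1+|x|)^{-d-1}.
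\]
On $\{X_T\in B\}$ we have $|X_0|\le n+|X_T-X_0|$. So the two sums on the right side of Lemma \ref{lem:entropy} are at most $n|B|S$ and $C|B|(1+S)$, respectively. Thus
\[
W\le C\sqrt n\,(1+S).
\]

Let $L=a\log n$, with $a$ to be chosen. Then $S\le L\overline\rho+S'$, where $S'$ is defined like $S$ with $Y\one_{\{Y>L\}}$ in place of $Y$. By \eqref{eq:mt}, $\E S'=\E_0[Y;Y>L]$. Cauchy--Schwarz and $\E_0|X_T|\le Cn$ give $\E_0e^{Y/4}\le Cn^{1/4}$. We can therefore fix $a=a(d,m)$ so that $\E S'\le Cn^{-dm/2}$.

Now let $D=(1-\overline\rho)_+\in[0,1]$ and $\Phi=D^{m-1}$. Then $\E D^m=-\Cov(\overline\rho,\Phi)$. By exchangeability $\E|\Phi-\Phi^y|=2\E(\Phi-\Phi^y)_+$, and
\[
(\Phi-\Phi^y)_+\le(m-1)D^{m-2}\one_{\{\overline\rho<1\}}|\overline\rho-\overline\rho^{\,y}|.
\]
On $\{\overline\rho<1\}$ we have $W\le C\sqrt n\,(\log n+S')$. With $\eta:=n^{3/2}r^{-d}\log n$, inequality \eqref{eq:covdensity} therefore gives
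\[
\|D\|_m^m\le C\eta\,\big(\|D\|_m^{m-2}+n^{-dm/2}\big).
\]
Since $r\le n$, we have $\eta\ge n^{-d}$, so $n^{-dm/2}\le\eta^{(m-2)/2}$. It follows that $\|D\|_m\le C\sqrt\eta$, which is part 2. \qed

\section{Proof of transience and construction of the invariant measure}

\begin{proof}[Proof of Proposition \ref{prop:transience}]
Fix $\theta'\in(1/d,1/s)$. Let $n=2^j$ and $r=\lfloor n^{\theta'}\rfloor$. Suppose that the walk visits $0$ at a time in $(n,2n]$. Then either $\sigma_r\ge n$, or the walk hits $0$ within $2n$ steps from time $\sigma_r+1$. Given $\om$ and the past, $X_{\sigma_r+1}$ is uniform on a set of at least $r^d$ points. So the annealed probability of such a visit is at most
\[
(1-q_r)^n+r^{-d}\,\E\sum_xP_{x,\om}[H_0\le2n]\le e^{-nq_r}+(2n+1)r^{-d},
\]
where we used \eqref{eq:mt}. This is summable in $j$. Hence $0$ is almost surely visited finitely often, and the chain, which is irreducible, is transient.
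\end{proof}

In the rest of the paper we assume (J$_s$) with $s<2d/3$, and we use the exponents fixed in \eqref{eq:theta}. We now prove Theorem \ref{thm:invariant}.

\subsection*{Existence}

We have $\rho_n=\lambda+(1-\lambda)\rho_n\Pi$. By \eqref{eq:split}, this reads
\[
\rho_n=(1-q_r)\rho_n\Pi^{(r)}+q_r\rho_n\Theta_r+\lambda(1-\rho_n\Pi).
\]
Iterating this relation in $L^1$ gives
\[
\rho_n=\Big[\rho_n\Theta_r+\frac\lambda{q_r}(1-\rho_n\Pi)\Big]K_r.
\]
Let $\one$ denote the constant field. Since $K_r$ is stochastic,
\[
\|\rho_n-\one K_r\|_1\le\|\rho_n\Theta_r-1\|_1+\frac2{nq_r}.
\]
The field $\rho_n\Theta_r$ has mean one, so the first term equals $2\E(1-\rho_n\Theta_r)_+$, and part 2 of Theorem \ref{thm:self} bounds it. Using the same $r=\lfloor n^\theta\rfloor$ for $n$ and for $2n$, we find
\begin{equation}\label{eq:cauchy}
\|\rho_{2n}-\rho_n\|_1\le Cn^{-\gamma}.
\end{equation}
Thus $\rho_{2^j}$ converges in $L^1$ to a field $\pi\ge0$ of mean one. Since $\|\rho_n\Pi-\rho_n\|_1\le2/n$, we have $\pi\Pi=\pi$. By \eqref{eq:mt}, this says that $\QQ:=\pi\,\PP$ is invariant for $(\overline\om_k)$.

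\subsection*{A moment of order larger than one}

Let $a=1/(d+1)$ and $Z=\sum_y(1+|y|)^{-d-1}\rho_n(y)$. Then $\E Z\le C$ and $\rho_n(y)^a\le Z^a(1+|y|)$. By \eqref{eq:mt},
\[
\E\rho_n^{1+a}=\E\sum_yR_n(0,y)\rho_n(y)^a\le\E\big[Z^aE_{0,\om}[1+|X_T|]\big]\le Cn.
\]
Interpolating between this bound and \eqref{eq:cauchy}, we see that $\|\rho_{2^{j+1}}-\rho_{2^j}\|_{1+\delta}$ is summable for small $\delta>0$. Hence $\pi\in L^{1+\delta}(\PP)$.

\subsection*{Negative moments}

Let $D_r:=(1-\pi\Theta_r)_+\in[0,1]$ and fix $m\ge2$. For $r\ge2$ put $r^*:=\lceil r^{1/(s\theta)}\rceil$. We claim that
\begin{equation}\label{eq:recursion}
\|D_r\|_m\le Cr^{-\gamma}+\|D_{r^*}\|_m.
\end{equation}
From $\pi=\pi\Pi$ and \eqref{eq:split} we get $\pi=\pi\Theta_{r^*}K_{r^*}$. Let
\[
k(x):=(K_{r^*}\Theta_r)(x,0),\qquad S:=\sum_xk(x),\qquad \overline D:=\frac1S\sum_xk(x)D_{r^*}(x)\in[0,1].
\]
Then
\[
\pi\Theta_r(0)=\sum_x\pi\Theta_{r^*}(x)\,k(x)\ge S(1-\overline D)\ge(S\wedge1)(1-\overline D),
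\]
and so $D_r(0)\le(1-S)_++(S\wedge1)\overline D$.

By Jensen's inequality, $((S\wedge1)\overline D)^m\le\sum_xk(x)D_{r^*}(x)^m$. The right side has mean $\E D_{r^*}^m$, by \eqref{eq:mt}.

The variable $S$ is the average $\overline\rho$ of Theorem \ref{thm:self} for the environment $\Pi^{(r^*)}$, with $n=1/q_{r^*}\ge r$. This $n$ is of order $r^{1/\theta}$, and the environment satisfies (E) with constants that do not depend on $r$. Therefore
\[
\|(1-S)_+\|_m\le C\big(r^{3/(2\theta)-d}\log r\big)^{1/2}\le Cr^{-\gamma}.
\]
This proves \eqref{eq:recursion}.

By the spatial ergodic theorem and bounded convergence, $\|D_r\|_m\to0$ as $r\to\infty$. Since $1/(s\theta)>1$, iterating \eqref{eq:recursion} gives $\|D_r\|_m\le Cr^{-\gamma}$. Finally, $\pi=\pi\Pi\ge q_r\,\pi\Theta_r$, so
\[
\PP[\pi<q_r/2]\le\PP[D_r>1/2]\le Cr^{-\gamma m}.
\]
As $m$ is arbitrary, $\pi$ has negative moments of all orders. In particular, $\QQ$ and $\PP$ are equivalent.

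\subsection*{Ergodicity and uniqueness}

This is the standard argument of \cite{Koz85}. If $\varphi$ is bounded and $\Pi\varphi=\varphi$, the invariance of $\QQ$ gives
\[
\E_\QQ\sum_z\om_0(z)\,(\varphi(z)-\varphi(0))^2=0.
\]
Hence $\varphi$ is almost surely invariant under all shifts, and so it is constant. Thus $\QQ$ is ergodic. An invariant probability that is absolutely continuous with respect to $\PP$ is also absolutely continuous with respect to the ergodic measure $\QQ$, and is therefore equal to it. \qed

\section{Proof of the invariance principle}

Let $\QQ_0:=\int P_{0,\om}\,d\QQ$. Under this law the sequence $(\overline\om_k)$ is stationary. By Theorem \ref{thm:invariant} and H\"older's inequality, for every $m$ there is $m'$ such that
\begin{equation}\label{eq:equiv}
\|Y\|_{L^m(\QQ_0)}\le C\|Y\|_{L^{m'}(\PP_0)},\qquad \|Y\|_{L^m(\PP_0)}\le C\|Y\|_{L^{m'}(\QQ_0)}
\end{equation}
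for all random variables $Y$. We write $Y_n\prec n^\beta$ if, for all $m<\infty$ and $\eps>0$, the $L^m$ norm of $Y_n$ is at most $C_{m,\eps}\,n^{\beta+\eps}$ for all $n\ge2$. By \eqref{eq:equiv}, it does not matter whether we use $\PP_0$ or $\QQ_0$.

\subsection{The corrector grows slower than the diffusive scale}

\begin{prop}\label{prop:corrector}
Let $g$ be a bounded function of $\om_0$ with $\E_\QQ[g]=0$, and let $u_n=G_ng$. Then $u_n(0)\prec n^{1/2-\gamma_0}$.
\end{prop}

\begin{proof}
Assume $|g|\le1$, so that $|u_n|\le n$. We show that
\begin{equation}\label{eq:step}
u_n(0)\prec n^\beta\quad\Longrightarrow\quad u_n(0)\prec n^{b-\gamma_0},\qquad\text{where }b:=\max\{\beta,1/2\}.
\end{equation}
Starting from $\beta=1$, finitely many applications of \eqref{eq:step} prove the proposition. Let $A_k:=\sum_{i<k}g(X_i)$ and $r:=\lfloor n^\theta\rfloor$.

\medskip\noindent\emph{Step 1: sums along the path.}
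The equation for $u_n$ can be written as
\begin{equation}\label{eq:poisson}
g=u_n-\Pi u_n+\tfrac1n\Pi u_n.
\end{equation}
Taking $n=k\ge2$ gives
\[
V_k:=\sum_{i<k}\Pi^ig=u_k-\Pi^ku_k+\frac1k\sum_{i=1}^k\Pi^iu_k.
\]
Since $\Pi$ is a contraction of $L^m(\QQ)$, we get $V_k\prec k^\beta$. Lemma \ref{lem:dyadic} in the appendix then gives $A_k\prec k^b$. Summing high moments over $k$, we see that for every $\eps>0$ the variable
\begin{equation}\label{eq:Z}
Z_\eps:=\sup_{k\ge1}k^{-b-\eps}|A_k|
\end{equation}
has finite moments of all orders.

\medskip\noindent\emph{Step 2: the corrector averaged over $B_r$.}
Let $f:=\Theta_ru_n(0)$ and $\tilde f:=f-\E f$. Then $f$ is the quenched expectation of $F:=A_{T+1}$ for the walk started uniformly in $B_r$. The annealed law of $F$ does not depend on the starting point, so \eqref{eq:Z} gives $F\prec n^b$. By Lemmas \ref{lem:site} and \ref{lem:energy},
\[
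\sum_y|f-f^y|\le W:=\Lambda^4\Big(2n+\frac1{|B_r|}\sum_{x\in B_r}\big(2nE_{x,\om}[F^2]\big)^{1/2}\Big)\prec n^{1/2+b}.
\]

Fix an even $m$ and $\eps>0$, and let $\Phi=\tilde f^{\,m-1}$ and $M=n^{b+\eps}$. The annealed mean of $|F|\one_{\{|F|>M\}}$ decays faster than any power of $n$, while $|\Phi|\le(2n)^{m-1}$. So this part of $F$ contributes at most a constant to $\Cov(f,\Phi)$. Apply Lemma \ref{lem:osss} to $F\one_{\{|F|\le M\}}$, and then \eqref{eq:moment}. This gives
\[
\|\tilde f\|_m^m\le C+C\,n^{b+\eps}\cdot nr^{-d}\cdot n^{1/2+b+\eps}\,\|\tilde f\|_m^{m-2}.
\]
Since $n^{3/2}r^{-d}\le Cn^{-2\gamma_0}$ and $b>\gamma_0$, we conclude that
\begin{equation}\label{eq:ftilde}
\tilde f\prec n^{b-\gamma_0}.
\end{equation}

\medskip\noindent\emph{Step 3: waiting for a uniform jump.}
Let $\sigma=\sigma_r$ be as in Section \ref{sec:split}. Split the sum defining $u_n(0)$ at the first marked step. Since $T$ is memoryless,
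\[
u_n(0)=E_{0,\om}\big[A_{(\sigma\wedge T)+1}\big]+E_{0,\om}\big[\one_{\{\sigma<T\}}\Theta_ru_n(X_\sigma)\big].
\]
The probability of $\{\sigma<T\}$ does not depend on $\om$. Hence, with the deterministic constant $c_n:=P[\sigma<T]\,\E f$,
\[
|u_n(0)-c_n|\le E_{0,\om}\big[Z_\eps(\sigma+1)^{b+\eps}\big]+E_{0,\om}\big[|\tilde f(X_\sigma)|\big].
\]

We have $\sigma\prec n^{s\theta}$. Also $s\theta b\le b-\gamma_0$, because $b\ge1/2$. As $\eps$ is arbitrary, the first term contributes $\prec n^{b-\gamma_0}$. For the second term, write
\[
|\tilde f(X_\sigma)|\le(\sigma+1)^\eps\sup_{k\ge0}\,(k+1)^{-\eps}|\tilde f(X_k)|.
\]
If $\eps m>1$, stationarity bounds the $L^m(\QQ_0)$ norm of the supremum by $C\|\tilde f\|_{L^m(\QQ)}$. Together with \eqref{eq:ftilde}, this gives
\[
u_n(0)-c_n\prec n^{b-\gamma_0}.
\]
Finally, $\E_\QQ[u_n]=n\E_\QQ[g]=0$, so $|c_n|\le\E_\QQ|u_n-c_n|\prec n^{b-\gamma_0}$. This proves \eqref{eq:step}.
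\end{proof}

\subsection{Martingale approximation}

Now assume that $\sum_z|z|^2p(z)<\infty$. Apply Proposition \ref{prop:corrector} to the coordinates of $g=\mathsf d-v$. From here on $u_n$ takes values in $\R^d$, and $|\cdot|$ denotes the Euclidean norm. For every $m$,
\begin{equation}\label{eq:ubound}
\|u_n\|_{L^m(\QQ)}\le C_mn^{1/2-\gamma}.
\end{equation}

Let $\mathcal L$ be the space of functions $h(\om,z)$ with $\|h\|_{\mathcal L}^2:=\E_\QQ\sum_z\om_0(z)|h(\om,z)|^2<\infty$. Put $h_n(\om,z):=u_n(z)-\Pi u_n(0)$ and $w:=u_{2n}-u_n$. By the invariance of $\QQ$,
\[
\|h_{2n}-h_n\|_{\mathcal L}^2=\E_\QQ|w|^2-\E_\QQ|\Pi w|^2\le2\,\E_\QQ\big[w\cdot(w-\Pi w)\big].
\]
By \eqref{eq:poisson}, $w-\Pi w=\frac1n\Pi u_n-\frac1{2n}\Pi u_{2n}$. So \eqref{eq:ubound} bounds the right side by $Cn^{-2\gamma}$. Along $n=2^j$, therefore, $h_n$ converges in $\mathcal L$ to some $h$, and $\|h_n-h\|_{\mathcal L}\le Cn^{-\gamma}$.

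Define
\[
\xi(\om,z):=z-\mathsf d(\om)+h(\om,z),\qquad
\Sigma:=\E_\QQ\sum_z\om_0(z)\,\xi(\om,z)\xi(\om,z)^{t},
\]
and let $M_k:=\sum_{i<k}\xi(\overline\om_i,X_{i+1}-X_i)$. We have $\xi\in\mathcal L$ and $\sum_z\om_0(z)\xi(\om,z)=0$. So, for almost every $\om$, $(M_k)$ is a square integrable martingale under $P_{0,\om}$. By the ergodic theorem, almost surely,
\[
\frac1n\sum_{i<n}\sum_z\om_{X_i}(z)\,(\xi\xi^t)(\overline\om_i,z)\to\Sigma,\qquad
\frac1n\sum_{i<n}\sum_z\om_{X_i}(z)\,\big(|\xi|^2\one_{\{|\xi|>\eps\sqrt n\}}\big)(\overline\om_i,z)\to0
\]
for every $\eps>0$. These are the covariance and Lindeberg hypotheses of the functional central limit theorem for martingales \cite{Hel82}. Hence $M_{\lfloor nt\rfloor}/\sqrt n$ converges in law under $P_{0,\om}$ to a Brownian motion with covariance $\Sigma$, for almost every $\om$.

It remains to compare $M$ with $X$. For $n=2^j$ and $k\le n$, equation \eqref{eq:poisson} gives
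\[
X_k-kv-M_k=u_n(0)-u_n(X_k)+\frac1n\sum_{i<k}\Pi u_n(X_i)+\sum_{i<k}(h_n-h)(\overline\om_i,X_{i+1}-X_i).
\]
We take the maximum over $k\le n$ and estimate it in $L^2(\QQ_0)$. By \eqref{eq:ubound} and stationarity, the first three terms contribute at most $C_mn^{1/m+1/2-\gamma}$, for every $m\ge2$. By Doob's inequality, the last term contributes at most $Cn^{1/2-\gamma}$. Choosing $m$ large,
\[
\Big\|\max_{k\le n}|X_k-kv-M_k|\Big\|_{L^2(\QQ_0)}\le Cn^{1/2-\gamma/2}.
\]
The Borel--Cantelli lemma along $n=2^j$ shows that $\max_{k\le n}|X_k-kv-M_k|=o(\sqrt n)$, $\QQ_0$-almost surely. Since $\QQ$ and $\PP$ are equivalent, the convergence in Theorem \ref{thm:clt} follows.

\subsection{The covariance is positive definite}

Suppose that $\ell\cdot\Sigma\ell=0$ for some $\ell\in\R^d$. Let $e$ be a coordinate vector. Since $\om_0(\pm e)\ge c_0/\Lambda$, we have $\ell\cdot\xi(\om,\pm e)=0$ almost surely. Subtracting the two relations,
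\[
2\,\ell\cdot e=-\ell\cdot\big(h(\om,e)-h(\om,-e)\big).
\]
Here $h(\om,e)-h(\om,-e)$ is the limit of $u_n(e)-u_n(-e)$ in $L^2(\QQ)$. It is also the limit in $L^1(\PP)$, because $\E|Y|\le\E[\pi^{-1}]^{1/2}\|Y\|_{L^2(\QQ)}$. By stationarity, $u_n(e)-u_n(-e)$ has mean zero under $\PP$. Hence $\ell\cdot e=0$ for every coordinate vector $e$, and $\ell=0$. This completes the proof of Theorem \ref{thm:clt}. \qed

\begin{appendices}
\section{Moments of additive functionals}

The following is a simple case of the inequality of Peligrad, Utev and Wu \cite{PUW07}. We include the proof for completeness. As above, $g$ is bounded, $A_k=\sum_{i<k}g(X_i)$ and $V_k=\sum_{i<k}\Pi^ig$.

\begin{lem}\label{lem:dyadic}
Let $m\ge2$ and $\beta>1/2$. If $\|V_k\|_{L^m(\QQ)}\le ak^\beta$ for all $k\ge1$, then $\|A_k\|_{L^m(\QQ_0)}\le C_{m,\beta}\,ak^\beta$ for all $k\ge1$.
\end{lem}

\begin{proof}
By stationarity and the binary expansion of $k$, it suffices to treat $k=2^J$. For $0\le j\le J$, let
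\[
U_j:=\sum_{0\le i<2^{J-j}}V_{2^j}(X_{i2^j}).
\]
Then $U_0=A_{2^J}$ and $U_J=V_{2^J}(X_0)$. Since $V_{2^{j+1}}=V_{2^j}+\Pi^{2^j}V_{2^j}$,
\[
U_j-U_{j+1}=\sum_{0\le i<2^{J-j-1}}\Big(V_{2^j}(X_{(2i+1)2^j})-\Pi^{2^j}V_{2^j}(X_{2i2^j})\Big).
\]
The summands are martingale differences, each of $L^m(\QQ_0)$ norm at most $2a2^{j\beta}$. Burkholder's inequality gives
\[
\|U_j-U_{j+1}\|_{L^m(\QQ_0)}\le C_m\,a\,2^{(J-j)/2}\,2^{j\beta}.
\]
Since $\beta>1/2$, the sum over $j$ is at most $C_{m,\beta}\,a\,2^{J\beta}$.
\end{proof}
\end{appendices}

\end{document}
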